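\documentclass[a4paper]{amsart}
\usepackage{lmodern,mathtools,amssymb,enumerate,microtype}
\usepackage[margin=1.4in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\GW}{\mathcal{GW}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\Top}{\mr{Top}}
\newcommand{\Or}{\mr{O}}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
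\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The range in which Euclidean bundles contain disc bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n \geq 5$ there is a topological $\bR^n$-bundle over a closed $(n+3)$-manifold which contains no disc bundle. Thus Stern's existence theorem of 1973, for bases of dimension at most $n+2$, is optimal for every $n \geq 6$. For these $n$ our examples have a nowhere zero section and yet do not split off a trivial line. The proof uses cobordism categories and hermitian $K$-theory to extend to topological bundles the divisibility of the signature forced by $4j$ independent vector fields.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper determines the range of dimensions in which a topological $\bR^n$-bundle has to contain a disc bundle. By an \emph{$\bR^n$-bundle} we mean a fibre bundle with fibre $\bR^n$ whose structure group is the group $\Top(n)$ of origin-preserving homeomorphisms. It \emph{contains a disc bundle} if its zero section has a closed neighbourhood which is a bundle with fibre $(D^n,0)$ under the given projection. For a vector bundle a Riemannian metric provides such a neighbourhood, but Browder discovered that in general there is none \cite{browder}. Stern then proved that for $n \geq 6$ there is always one if the base has dimension at most $n+2$ \cite{stern73,stern75}. Our main result is that one more dimension suffices for a counterexample, in every rank.

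\begin{atheorem}\label{thm.main}
For every $n \geq 5$ there is an $\bR^n$-bundle $\xi_n$ over the closed $(n+3)$-manifold $S^8 \times T^{n-5}$ which contains no disc bundle. If $n \geq 6$, then $\xi_n$ has a nowhere zero section but is not the Whitney sum of an $\bR^{n-1}$-bundle and a trivial line.
\end{atheorem}

\begin{corollary*}
Let $n \geq 6$. All $\bR^n$-bundles over all finite $k$-dimensional complexes contain a disc bundle if and only if $k \leq n+2$.
\end{corollary*}

The obstruction comes from the signature. By work of Mayer and of Atiyah and Dupont, independent vector fields on a closed smooth manifold force its signature to be divisible by a power of $2$ \cite{mayer,atiyahdupont}; see also \cite[\S IV.2]{lawsonmichelsohn}. These arguments use elliptic operators. We prove a topological version, in which $L_k$ denotes the rational Hirzebruch class of a topological bundle.

\begin{atheorem}\label{thm.signature}
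Let $X$ be a closed oriented topological $4k$-manifold, let $1 \leq j \leq k$, and let $\zeta$ be an $\bR^{4k-4j}$-bundle over $X$ which is stably fibre homotopy equivalent to the tangent bundle of $X$. Then $\langle L_k(\zeta),[X] \rangle$ is an integer divisible by $2^{2j+1}$, and by $2^{2j+2}$ if $j$ is odd.
\end{atheorem}

In particular, if the tangent bundle of $X$ splits off $4$ trivial lines then the signature of $X$ is divisible by $16$. Theorem \ref{thm.main} is deduced from the case $j=1$ in three steps:
\begin{enumerate}[(1)]
\item The stable bundle over $S^8$ given by a generator of $\pi_8(\mr{G}/\Top)$ is represented by an $\bR^5$-bundle $\eta$.
\item The product of $\eta$ with the tangent bundle of $(\bC P^2)^m$ has a nowhere zero section. A disc bundle would allow us to split off a line, and this contradicts Theorem \ref{thm.signature}.
\item In large rank, the first obstruction to finding a disc bundle is a characteristic class with coefficients in $\bZ/2$. Step (2) determines its value on the product of $\eta$ with the universal vector bundle, and we may then replace $(\bC P^2)^m$ by a torus.
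\end{enumerate}
The bundle $\xi_n$ is the product of $\eta$ with $n-5$ M\"obius bands. Step (3) is what allows us to reach all ranks, although the signature only sees ranks congruent to $1$ modulo $4$.

\begin{remark}
The closest earlier result is Weiss' theorem that the Milnor sphere $\Sigma^{4k-1}$ does not lie in the third Gromoll group \cite{weiss}; see \cite[Theorem 1.4]{wang} for $k \geq 4$. From it one can extract an $\bR^n$-bundle over $S^{n+3}$ without a disc bundle when $n = 4k-3$. The idea that the signature modulo $16$ is tied to $\pi_3 \mr{Wh}^\mr{Diff}(\ast)$ is due to Weiss. What is new here is that a single bundle over $S^8$ carries this obstruction into all ranks $n \geq 5$.

Theorem \ref{thm.signature} is in the spirit of the index theory of Weiss and Williams \cite{weisswilliams}, though we do not use their results. For total spaces of fibre bundles, divisibility of signatures has been studied through Grothendieck--Witt theory by Randal-Williams \cite{rwsignature}.
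\end{remark}

\begin{remark}
The ranks $n \leq 4$ are covered by known results, see Section \ref{sec.low}. We leave one case undecided: whether every $\bR^5$-bundle over a $7$-dimensional complex contains a disc bundle.
\end{remark}

Section \ref{sec.consequences} gives applications to tubular neighbourhoods and to concordances of discs.

\subsection{Conventions}

\begin{convention}
Apart from universal bundles, all bundles are over finite complexes or compact manifolds. Isomorphisms of $\bR^n$-bundles preserve zero sections. We write $\epsilon$ for the trivial line bundle, $\oplus$ for Whitney sums and $\times$ for external products.
\end{convention}

\begin{convention}
Chain complexes are graded homologically, and chains and cochains have real coefficients. The Chern character of a real vector bundle is that of its complexification.
\end{convention}

\section{Recollection on disc bundles}

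The material in this section is classical, see \cite{browder,kuiperlashof,stern75}. We include the short arguments in order to have the statements in the form that we need. We use Kister's theorem throughout: every microbundle contains an $\bR^n$-bundle, which is unique up to isomorphism \cite{kister}.

\subsection{Sphere bundles and sections}

Let $H(n)$ be the group of homeomorphisms of $S^{n-1}$. The fibrewise open cone on an $S^{n-1}$-bundle $S$ is an $\bR^n$-bundle $c(S)$, and this construction is classified by a map $BH(n) \to B\Top(n)$.

\begin{lemma}\label{lem.cone}
An $\bR^n$-bundle $\xi$ contains a disc bundle if and only if $\xi \cong c(S)$ for some $S^{n-1}$-bundle $S$, that is, if and only if its classifying map lifts to $BH(n)$.
\end{lemma}

\begin{proof}
The open cone contains the closed cone of radius $1$. Conversely, let $D \subset \xi$ be a disc bundle. By the Alexander trick, coning is a homotopy equivalence from $H(n)$ to the group of homeomorphisms of $(D^n,0)$, so $D$ is isomorphic to the closed cone on its fibrewise boundary $S$. The fibrewise interior of $D$ is then isomorphic to $c(S)$. It has the same underlying microbundle as $\xi$, so is also isomorphic to $\xi$.
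\end{proof}

\begin{lemma}\label{lem.sections} \
\begin{enumerate}[(i)]
\item Every bundle of the form $\zeta \oplus \epsilon$ contains a disc bundle.
\item If $\xi$ contains a disc bundle and has a nowhere zero section, then $\xi \cong \zeta \oplus \epsilon$ for some $\zeta$.
\item If $\xi$ contains a disc bundle, then so does $\xi \times V$ for every vector bundle $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be a section of a sphere bundle $S$, and let $T^v$ denote the vertical tangent microbundle. The pullback of $T^v c(S)$ along the zero section is $c(S)$. The complement of the zero section is $S \times (0,\infty)$, so the pullback of $T^v c(S)$ along $(s,1)$ is $s^* T^v S \oplus \epsilon$. These two sections are homotopic, and hence
\begin{equation}\label{eqn.cone}
c(S) \cong s^* T^v S \oplus \epsilon.
\end{equation}
For (i), let $S$ be the fibrewise one-point compactification of $\zeta$ and let $s$ be the zero section. For (ii), write $\xi \cong c(S)$ and project the given section to $S$. For (iii), take the product with a disc bundle of $V$.
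\end{proof}

\subsection{The first obstruction}

Let $F_n$ be the homotopy fibre of $BH(n) \to B\Top(n)$. Both $\Or(n)$ and $H(n)$ act transitively on $S^{n-1}$, so comparing stabilisers gives $H(n)/\Or(n) \simeq \Top(n-1)/\Or(n-1)$. The identification \eqref{eqn.cone} turns the map from this space to $\Top(n)/\Or(n)$ into the stabilisation map, and therefore
\begin{equation}\label{eqn.relative}
\pi_i(F_n) \cong \pi_i\big(\Top(n)/\Or(n),\Top(n-1)/\Or(n-1)\big).
\end{equation}
Theorem \ref{thm.stability} now says that $F_n$ is $(n+1)$-connected for $n \geq 6$, which gives Stern's theorem. It also provides an $n_0 \geq 6$ such that $\pi_{n+2}(F_n) \cong \bZ/2$ for all $n \geq n_0$.

\begin{definition}
For $n \geq n_0$, let $o \in H^{n+3}(B\Top(n);\bZ/2)$ be the primary obstruction to a section of $BH(n) \to B\Top(n)$. We write $o(\xi)$ for the resulting characteristic class of an $\bR^n$-bundle $\xi$.
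\end{definition}

The coefficients are untwisted since $\bZ/2$ has no non-trivial automorphisms. Obstruction theory and Lemma \ref{lem.cone} give the following.

\begin{lemma}\label{lem.obstruction}
Let $\xi$ be an $\bR^n$-bundle with $n \geq n_0$. If $\xi$ contains a disc bundle then $o(\xi)=0$. The converse holds if the base has dimension at most $n+3$.
\end{lemma}

\section{Divisibility of signatures}

In this section we prove Theorem \ref{thm.signature}. Fix $d \geq 8$ divisible by $4$. Let $MT\mr{STop}(d)$ be the Thom spectrum of the inverse of the universal oriented $\bR^d$-bundle, with Thom class in degree $-d$, and let $MT\mr{SO}(d)$ be its analogue for vector bundles. We shall construct a map
\[I \colon \Omega^\infty MT\mr{STop}(d) \lra \bZ \times B\Or\]
and compute its effect on rational homotopy groups.

\subsection{Geometric cobordism categories}

Let $\Cob^\Top(d)$ be the non-unital topological category of closed oriented topological $(d-1)$-manifolds and oriented cobordisms between them, and let $\Cob^\mr{Diff}(d)$ be its smooth counterpart. The smooth case of the next theorem is due to Galatius, Madsen, Tillmann and Weiss \cite{gmtw}. The topological case is due to Gomez Lopez and Kupers \cite{glk}, whose theorem we apply to the universal oriented bundle.

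\begin{theorem}\label{thm.gmtw}
There are weak equivalences
\[B\Cob^\mr{Diff}(d) \simeq \Omega^{\infty-1}MT\mr{SO}(d) \qquad \text{and} \qquad B\Cob^\Top(d) \simeq \Omega^{\infty-1}MT\mr{STop}(d).\]
\end{theorem}

Both are given by the same zigzag through spaces of submanifolds of Euclidean space \cite[Sections 4--7]{glk}, so they are compatible with forgetting smooth structures.

A smooth oriented bundle $\pi \colon E \to B$ with closed $d$-dimensional fibres is a family of endomorphisms of the empty manifold. It thus gives a map $\alpha_\pi \colon B \to \Omega B\Cob^\mr{Diff}(d) \simeq \Omega^\infty MT\mr{SO}(d)$, which is the fibrewise Pontryagin--Thom map. By the Thom isomorphism, a class $y \in H^{d+i}(B\mr{SO}(d);\bQ)$ with $i>0$ gives a class $\kappa_y \in H^i(\Omega^\infty MT\mr{SO}(d);\bQ)$, and $\alpha_\pi^* \kappa_y = \pi_!\, y(T^v E)$. The primitive rational cohomology classes of positive degree on $\Omega^\infty$ of a spectrum are those which come from the spectrum, so every primitive class of positive degree is of the form $\kappa_y$.

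\subsection{Passing to algebra}

We use the notation of Appendix \ref{sec.hermitian}. Let $\cD$ be the $\infty$-category of perfect complexes of real vector spaces, with the Poincar\'e structure
\[\Phi(C) \coloneqq \hom(C \otimes C,\bR)^{hC_2}.\]
Since $d/2$ is even, the shift $C \mapsto C[d/2]$ is an equivalence $(\cD,\Phi^{[-d]}) \simeq (\cD,\Phi)$. The following comparison is the motivating example for the algebraic cobordism categories of \cite{nine2,hebestreitsteimle}. We give the construction in order to make clear that it needs no smooth structures.

\begin{lemma}\label{lem.functor}
There is a map of semisimplicial spaces
\[N_\bullet \Cob^\Top(d) \lra \mr{Pn}\, Q_\bullet(\cD,\Phi^{[1-d]})\]
which sends the empty manifold to $0$, and sends a closed oriented $d$-manifold $M$ to the endomorphism of $0$ given by $C^*(M)$ with its Poincar\'e duality form.
\end{lemma}

\begin{proof}
A $p$-simplex consists of composable cobordisms $W_1,\ldots,W_p$ between objects $Y_0,\ldots,Y_p$. For $a \leq b$ let $W_{ab}$ be the composite cobordism from $Y_a$ to $Y_b$, with $W_{aa} = Y_a$. This is a diagram of finite homotopy types indexed by the poset $P_p$ of non-empty subintervals of $[p]$, and the face maps correspond to restriction of diagrams. By Mayer--Vietoris, the complexes $C^*(W_{ab})$ form an object of $Q_p(\cD,\Phi^{[1-d]})$.

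For a finite homotopy type $Z$ the diagonal gives a natural map
\[C_*(Z) \lra (C_*(Z) \otimes C_*(Z))^{hC_2} \simeq \Phi(C^*(Z)).\]
Hence a point of the space $\Omega^{\infty+d-1} \lim_{P_p} C_*(W_{ab})$ determines a hermitian form on our object, naturally in the diagram and in $[p]$. The limit can be computed on the intervals of length at most one, so it is the fibre of the map
\[\bigoplus_{a=0}^p C_*(Y_a) \lra \bigoplus_{a=1}^p C_*(W_a)\]
given by the differences of the boundary inclusions. This fibre has no homology in degrees $\geq d$. The space in question is therefore homotopy discrete. Its components are the tuples of classes $y_a \in H_{d-1}(Y_a)$ and $w_a \in H_d(W_a,\partial W_a)$ with $\partial w_a = y_a - y_{a-1}$.

These spaces thus form a covering space of $N_p \Cob^\Top(d)$, and the fundamental classes give a section of it. The sections are compatible with the face maps, and as the fibres are discrete there are no higher coherences to provide. The resulting hermitian forms are non-degenerate by Poincar\'e--Lefschetz duality.
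\end{proof}

By Theorem \ref{thm.groupcompletion}, $\GW(\cD,\Phi)$ is the group completion of $\bigsqcup_{p,q} B\Or(p,q)^\delta$, where $\delta$ indicates the discrete topology. Passing to the usual topology and using $\Or(p,q) \simeq \Or(p) \times \Or(q)$, we obtain an infinite loop map
\[\mr{pos} \colon \GW(\cD,\Phi) \lra \bZ \times B\Or.\]
It sends a flat bundle $H$ of non-degenerate symmetric forms to a maximal positive definite subbundle $H^+$.

\begin{definition}
The map $I$ is the composite
\[\Omega^\infty MT\mr{STop}(d) \simeq \Omega B\Cob^\Top(d) \lra \GW(\cD,\Phi^{[-d]}) \simeq \GW(\cD,\Phi) \xrightarrow{\ \mr{pos}\ } \bZ \times B\Or,\]
in which the unlabelled arrow is obtained from Lemma \ref{lem.functor} by realising and taking loops. It is a map of $H$-spaces.
\end{definition}

\subsection{The rational computation}

\begin{lemma}\label{lem.bundles}
Let $\pi \colon E \to B$ be a smooth oriented bundle with closed $d$-dimensional fibres. For $j \geq 1$ we have
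\[2^{2j+1}\, \alpha_\pi^* I^* \mr{ch}_{2j} = \pi_!\, L_{d/4+j}(T^v E) \in H^{4j}(B;\bQ),\]
up to a sign which depends only on orientation conventions.
\end{lemma}

\begin{proof}
The shifted cochain complexes $C^*(E_b)[d/2]$ of the fibres form a Poincar\'e object $C$ of the category $\cD^B$ of local systems. The map $I \circ \alpha_\pi$ is the image of its class under the homomorphisms
\[\pi_0 \GW(\cD^B,\Phi^B) \lra [B,\GW(\cD,\Phi)] \xrightarrow{\ \mr{pos}\ } KO^0(B).\]
Let $A \coloneqq \tau_{\geq 1} C$. The homotopy groups of $\Phi^B(A)$ lie in degrees $\leq -2$, so $A \to C$ is isotropic in a unique way. We have $A^\perp = \tau_{\geq 0} C$, and $A^\perp/A$ is the flat bundle $H$ of middle-dimensional cohomology groups with its intersection form. By \eqref{eqn.surgery} and the Postnikov filtration of $A$,
\[[C] = [H] + \sum_{i \geq 1} (-1)^i [\mr{hyp}(H_i(C))].\]
The positive part of $\mr{hyp}(H_i(C))$ is isomorphic to the flat bundle $H_i(C)$, and the rational Chern character of a flat bundle vanishes in positive degrees. Hence $\alpha_\pi^* I^* \mr{ch}_{2j} = \mr{ch}_{2j}(H^+)$. Since $H = H^+ \oplus H^-$ is flat too, this equals $\frac{1}{2}\mr{ch}_{2j}(H^+ - H^-)$.

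Atiyah's signature theorem for families \cite{atiyah} says that
\[\mr{ch}(H^+ - H^-) = \pi_! \prod_{i=1}^{d/2} \frac{x_i}{\tanh(x_i/2)},\]
where the $x_i$ are the formal roots of $T^v E$. The component of the product in degree $4l$ is $2^{d/2-2l} L_l(T^v E)$, and for $l = d/4+j$ the coefficient is $2^{-2j}$.
\end{proof}

For $x \in \pi_{4j} MT\mr{STop}(d)$, let $L(x) \in \bQ$ be the value of $L_{d/4+j}$ on the image of $x$ in $H_{d+4j}(B\mr{STop}(d);\bQ)$ under the Hurewicz map and the Thom isomorphism.

\begin{proposition}\label{prop.index}
If $d > 4j > 0$, then every $x \in \pi_{4j} MT\mr{STop}(d)$ satisfies
\[L(x) = \pm 2^{2j+1} \langle \mr{ch}_{2j}(I_* x),[S^{4j}] \rangle.\]
\end{proposition}

\begin{proof}
Both sides are homomorphisms to $\bQ$. By Theorem \ref{thm.rational} and the Thom isomorphism, $MT\mr{SO}(d) \to MT\mr{STop}(d)$ is rationally surjective on $\pi_{4j}$, so we may assume that $x$ comes from $MT\mr{SO}(d)$.

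As $I$ is a map of $H$-spaces, the pullback of $2^{2j+1} \mr{ch}_{2j}$ to $\Omega^\infty MT\mr{SO}(d)$ is primitive. It is therefore $\kappa_y$ for some $y \in H^{d+4j}(B\mr{SO}(d);\bQ)$. By Lemma \ref{lem.bundles}, the classes $y$ and $\pm L_{d/4+j}$ have the same fibre integrals on all smooth oriented bundles with closed $d$-dimensional fibres. Ebert proved that for even $d$ a rational class of degree $>d$ is determined by these fibre integrals \cite{ebert}. Thus $y = \pm L_{d/4+j}$, and we evaluate $\kappa_y$ on $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.signature}]
Replacing $(X,\zeta)$ by $(X \times \bC P^2,\zeta \times T\bC P^2)$ changes neither $j$ nor the number in question. We may thus assume that $d \coloneqq 4k-4j$ satisfies $d \geq 8$ and $d > 4j$.

By hypothesis $\zeta$ is orientable and there is an equivalence of Thom spectra $X^{-\zeta} \simeq \Sigma^{4j} X^{-TX}$. The Pontryagin--Thom collapse of $X$ therefore gives an element of $\pi_{4j}(X^{-\zeta})$ whose Hurewicz image corresponds to $[X]$, for a suitable orientation of $\zeta$. Its image $x \in \pi_{4j} MT\mr{STop}(d)$ has $L(x) = \langle L_k(\zeta),[X] \rangle$. By Bott periodicity, $\mr{ch}_{2j}$ takes integer values on $\pi_{4j}(B\Or)$, and even values when $j$ is odd. Now apply Proposition \ref{prop.index}.
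\end{proof}

\section{Milnor bundles over \texorpdfstring{$S^8$}{the 8-sphere}}

The surgery obstruction, which is one eighth of a signature, is an isomorphism $\pi_8(\mr{G}/\Top) \cong \bZ$ \cite[Essay V]{kirbysiebenmann}. Hence one of the generators maps to an element $\mu \in \pi_8(B\Top)$ which has trivial stable spherical fibration and satisfies $\langle L_2(\mu),[S^8] \rangle = 8$.

\begin{definition}
A \emph{Milnor bundle} is an $\bR^5$-bundle over $S^8$ whose stable class is $\mu$.
\end{definition}

For any $\bR^5$-bundle $\eta$ over $S^8$, let $Z(\eta)$ be the complement of the zero section in $\eta \oplus \epsilon$. Its fibres are homotopy equivalent to $S^5$, and it has two sections $(0,\pm 1)$. Using $(0,1)$ as the fibrewise base point, it is classified by an element
\[J(\eta) \in \pi_7(\Omega^5_1 S^5) \cong \pi_{12}(S^5),\]
whose image in $\pi_7^s \cong \pi_8(B\mr{G})$ classifies the stable spherical fibration of $\eta$. The homotopy groups used in this section are listed in Appendix \ref{sec.groups}.

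\subsection{Existence}

\begin{lemma}\label{lem.exists}
Milnor bundles exist.
\end{lemma}

\begin{proof}
The boundary map $\pi_8(B\Top(5)) \to \pi_7(\Top(5)/\Or(5))$ is surjective because $\pi_7(B\Or(5)) = 0$, and $\pi_7(\Top(5)/\Or(5)) \to \pi_7(\Top/\Or)$ is surjective by Theorem \ref{thm.stability}. So there is an $\eta_0 \in \pi_8(B\Top(5))$ with the same image in $\pi_7(\Top/\Or)$ as $\mu$. Its stable class is $\mu + v$ for some $v \in \pi_8(B\Or) \cong \bZ$.

The image of $v$ under the surjection $\pi_8(B\Or) \to \pi_7^s \cong \bZ/240$ is the stabilisation of $J(\eta_0) \in \bZ/30$. It is thus annihilated by $30$, which means that $v$ is divisible by $8$. Hence $v$ lifts to $\pi_8(B\Or(5))$, and subtracting a lift from $\eta_0$ gives a Milnor bundle.
\end{proof}

\subsection{Nowhere zero sections}

\begin{lemma}\label{lem.poles}
If $\eta$ is a Milnor bundle, then the sections $(0,-1)$ and $(0,1)$ of $\eta \oplus \epsilon$ are homotopic through nowhere zero sections.
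\end{lemma}

\begin{proof}
Write $Z = Z(\eta)$. As $\pi_{12}(S^5) \to \pi_7^s$ is injective we have $J(\eta)=0$, so $Z \simeq S^8 \times S^5$ as a fibrewise pointed space. The section $(0,-1)$ is a fibrewise pointed map $z \colon S^8 \times S^0 \to Z$. In the trivialisation it is given by an element $e \in \pi_8(S^5)$, and we must show that $e=0$.

The complements in $\eta \oplus \epsilon$ of the two closed half-lines of $\epsilon$ form an open cover of $Z$. Both have contractible fibres, each contains one of the two sections, and their intersection is $Y \times \bR$, where $Y$ is the complement of the zero section of $\eta$. Hence $Z$ is equivalent to the fibrewise unreduced suspension of $Y$. Write its points as $[y,t]$ with $t \in [0,1]$, so that $t=1$ is the base point and $t=0$ is the section $z$. The formula
\[[y,t] \longmapsto [y,ut] \wedge [y,t], \qquad u \in [0,1],\]
gives a fibrewise pointed homotopy from $z \wedge \mr{id} \colon Z \to Z \wedge Z$ to the diagonal.

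In the trivialisation the diagonal is the constant family of maps $S^5 \to S^{10}$, so it is null-homotopic. On the other hand $z \wedge \mr{id}$ represents $\Sigma^5 e \in \pi_8(\Omega^5 S^{10})$. Thus $\Sigma^5 e = 0$, and $e=0$ by the Freudenthal suspension theorem.
\end{proof}

\begin{lemma}\label{lem.nonzero}
Let $\eta$ be a Milnor bundle and let $V$ be a vector bundle of rank $r \geq 1$ over a closed smooth $r$-manifold $P$. Then $\eta \times V$ has a nowhere zero section.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.poles} and the contractibility of the fibres of $\eta \oplus \epsilon$, there is a continuous family $s_{u,t}$ of sections of $\eta \oplus \epsilon$, for $u \in [0,1]$ and $t \in [-1,1]$, such that
\begin{enumerate}[(i)]
\item $s_{0,t}$ is nowhere zero for all $t$, and
\item $s_{u,t} = (0,t)$ if $u=1$ or $t = \pm 1$.
\end{enumerate}
Pick a section $v$ of $V$ which is transverse to the zero section. Around its zeros choose disjoint cubes $[-1,1] \times [-1,1]^{r-1}$ and trivialisations of $V$ in which $v(t,y) = (t,y)$. Over the product of $S^8$ with each cube, replace the section $(0,v)$ of $\eta \times V$ by
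\[(b,t,y) \longmapsto \big(s_{|y|,t}(b),\,y\big) \in (\eta \oplus \epsilon) \oplus \epsilon^{r-1},\]
where $|y|$ is the maximum norm. By (ii) this agrees with $(0,v)$ over the boundary of the cube. It can only vanish where $y=0$, and by (i) it does not vanish there.
\end{proof}

\section{Bundles which contain no disc bundle}

In this section we prove Theorem \ref{thm.main}. Throughout, $\eta$ is an arbitrary Milnor bundle.

\subsection{Computing the obstruction}

\begin{proposition}\label{prop.projective}
Let $m \geq 1$ and $P = (\bC P^2)^m$. Then $\eta \times TP$ contains no disc bundle.
\end{proposition}

\begin{proof}
Suppose that it does. By Lemmas \ref{lem.nonzero} and \ref{lem.sections}(ii) we have $\eta \times TP \cong \zeta \oplus \epsilon$, where $\zeta$ has rank $4m+4$ and its base $X = S^8 \times P$ has dimension $4m+8$. Both $\eta$ and $TS^8$ have trivial stable spherical fibration, so $\zeta$ is stably fibre homotopy equivalent to $TX$. Theorem \ref{thm.signature} with $j=1$ says that $\langle L_{m+2}(\zeta),[X] \rangle$ is divisible by $16$. But
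\[\langle L_{m+2}(\zeta),[X] \rangle = \langle L_2(\eta),[S^8] \rangle \cdot \mr{sign}(P) = 8. \qedhere\]
\end{proof}

Let $\gamma_r$ be the universal vector bundle over $B\Or(r)$, and let $\iota \in H^8(S^8;\bZ/2)$ be the generator.

\begin{proposition}\label{prop.formula}
If $r>0$ is divisible by $4$ and $r+5 \geq n_0$, then
\[o(\eta \times \gamma_r) = \iota \times w_r \in H^{r+8}(S^8 \times B\Or(r);\bZ/2).\]
\end{proposition}

\begin{proof}
Over $S^8 \times B\Or(r-1)$ the bundle $\eta \times \gamma_r$ splits off a trivial line. By Lemmas \ref{lem.sections}(i) and \ref{lem.obstruction}, applied to finite skeleta, the class $o(\eta \times \gamma_r)$ vanishes there. It therefore lies in the ideal generated by $w_r$:
\[o(\eta \times \gamma_r) = a\, (\iota \times w_r) + 1 \times b\, w_r \qquad \text{with $a \in \bZ/2$ and $b \in H^8(B\Or(r);\bZ/2)$.}\]
The restriction of $\eta \times \gamma_r$ to $\{\ast\} \times B\Or(r)$ is a vector bundle, so $b\,w_r = 0$.

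Now let $P = (\bC P^2)^{r/4}$. The bundle $\eta \times TP$ is pulled back from $\eta \times \gamma_r$, has rank $r+5$, and has a base of dimension $r+8$. If $a$ were zero, it would contain a disc bundle by the converse in Lemma \ref{lem.obstruction}. This contradicts Proposition \ref{prop.projective}, so $a=1$.
\end{proof}

\subsection{The proof of Theorem \ref{thm.main}}

Let $\lambda$ be the M\"obius line bundle over $S^1$, and let $\lambda^{\times r}$ be its $r$-fold external product, a vector bundle over the torus $T^r$. Its top Stiefel--Whitney class is the non-zero element of $H^r(T^r;\bZ/2)$.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Take a Milnor bundle $\eta$, which exists by Lemma \ref{lem.exists}, and set $\xi_n \coloneqq \eta \times \lambda^{\times (n-5)}$. Choose $r \geq n-5$ satisfying the hypotheses of Proposition \ref{prop.formula}. Then
\[o(\xi_{r+5}) = \iota \times w_r(\lambda^{\times r}) \neq 0,\]
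so $\xi_{r+5}$ contains no disc bundle. Since $\xi_{r+5}$ is the product of $\xi_n$ with a vector bundle, Lemma \ref{lem.sections}(iii) shows that $\xi_n$ contains none either. By Lemma \ref{lem.sections}(i) it does not split off a trivial line. If $n \geq 6$, it has a nowhere zero section by Lemma \ref{lem.nonzero}.
\end{proof}

\begin{remark}
Since $\Top(5)/\mr{PL}(5)$ is a $K(\bZ/2,3)$ \cite[Essay V.5]{kirbysiebenmann}, every Milnor bundle has a PL structure. The $\xi_n$ are thus PL bundles which do not even contain a topological disc bundle.
\end{remark}

\subsection{Tubular neighbourhoods and concordances}\label{sec.consequences}

Normal bundles of topological submanifolds need not be unique, so Theorem \ref{thm.main} does not formally rule out a closed tubular neighbourhood of the zero section with a different projection. In rank $5$ its proof does. For earlier examples of submanifolds without closed tubular neighbourhoods see \cite{hirsch}.

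\begin{corollary}
There is a locally flat $8$-sphere in a $13$-manifold which has a normal $\bR^5$-bundle but has no normal disc bundle.
\end{corollary}

\begin{proof}
Take the zero section in the total space of a Milnor bundle $\eta$. The interior $\nu$ of a normal disc bundle would be an $\bR^5$-bundle which contains a disc bundle, by the proof of Lemma \ref{lem.cone}. We have $TS^8 \oplus \nu \cong TS^8 \oplus \eta$, since both are the restriction of the tangent microbundle of the ambient manifold \cite[\S 5]{milnor}. So $\nu$ is a Milnor bundle. The proof of Theorem \ref{thm.main} shows that no Milnor bundle contains a disc bundle.
\end{proof}

We used the fundamental group of the smooth concordance space $C(D^m)$ only for large $m$. In return we get information about it for all $m \geq 5$.

\begin{corollary}
For every $m \geq 5$ the group $\pi_1 C(D^m)$ is non-trivial. Equivalently, the $(m+2)$-connected map $\Top(m)/\Or(m) \to \Top(m+1)/\Or(m+1)$ is not $(m+3)$-connected.
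\end{corollary}

\begin{proof}
Otherwise $F_{m+1}$ would be $(m+3)$-connected by \eqref{eqn.relative} and Theorem \ref{thm.stability}. The classifying map of $\xi_{m+1}$, whose base has dimension $m+4$, would then lift to $BH(m+1)$.
\end{proof}

\subsection{Low ranks}\label{sec.low}

For $n \leq 4$ the inclusion $\Or(n) \to H(n)$ is a weak equivalence, and for $n \leq 3$ so is $\Or(n) \to \Top(n)$; the hardest cases follow from Hatcher's proof of the Smale conjecture \cite{hatcher}. So for $n \leq 3$ every $\bR^n$-bundle contains a disc bundle, and an $\bR^4$-bundle contains one if and only if it admits a vector bundle structure. The map $\Top(4)/\Or(4) \to \Top/\Or$ is $5$-connected \cite[Theorem 8.7A]{freedmanquinn}, so such a structure exists over every $3$-dimensional complex. It does not exist on the tangent bundle of the $E_8$-manifold.

The same connectivity statement, Theorem \ref{thm.stability} and \eqref{eqn.relative} show that $F_5$ is $5$-connected. The least dimension of a finite complex which carries an $\bR^n$-bundle without a disc bundle is therefore as follows.
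\[\begin{array}{c|cccc}
n & \leq 3 & 4 & 5 & \geq 6 \\ \hline
\text{least dimension} & \text{none} & 4 & 7 \text{ or } 8 & n+3
\end{array}\]

\appendix

\section{Results from the literature}

This appendix states the remaining results which are used above.

\subsection{Stability for \texorpdfstring{$\Top(m)/\Or(m)$}{Top(m)/O(m)}}

\begin{theorem}\label{thm.stability}
Let $m \geq 5$. The group
\[\pi_i\big(\Top(m+1)/\Or(m+1),\Top(m)/\Or(m)\big)\]
vanishes for $i \leq m+2$ and is isomorphic to $\pi_1 C(D^m)$ for $i = m+3$. For all sufficiently large $m$ we have $\pi_1 C(D^m) \cong \bZ/2$.
\end{theorem}

The first sentence is a consequence of smoothing theory and Cerf's pseudoisotopy theorem; see \cite[Essay V.5]{kirbysiebenmann} and \cite{burghelealashof}. For large $m$, Igusa's stability theorem \cite{igusa} and the stable parametrised $h$-cobordism theorem \cite{wjr} identify $\pi_1 C(D^m)$ with $\pi_3 \mr{Wh}^\mr{Diff}(\ast)$. This group is $\bZ/2$ by \cite{bokstedtwaldhausen}.

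\begin{theorem}\label{thm.rational}
For even $d \geq 6$, the map $B\mr{SO}(d) \to B\mr{STop}(d)$ is surjective on rational homology in degrees $\leq 2d-1$.
\end{theorem}

Indeed, both spaces are simply connected, and the rational homotopy groups of $\Top(d)/\Or(d)$ vanish in degrees $\leq 2d-2$ by \cite[Theorem A]{kupersrw} and Morlet's theorem. As we are free to increase $d$, the earlier computation of Farrell and Hsiang \cite{farrellhsiang} in Igusa's range would serve equally well.

\subsection{Hermitian \texorpdfstring{$K$}{K}-theory}\label{sec.hermitian}

We follow \cite{nine1,nine2}. For a Poincar\'e $\infty$-category $(\cC,\Phi)$ we write $\Phi^{[i]} = \Sigma^i \Phi$, and $\mr{Pn}(\cC,\Phi)$ for the space of Poincar\'e objects. Let $P_p$ be the poset of non-empty subintervals of $[p]$. The hermitian $Q$-construction $Q_p(\cC,\Phi)$ consists of the diagrams $C \colon P_p^\mr{op} \to \cC$ which send the square formed by two overlapping intervals, their union and their intersection to a pullback square. Its Poincar\'e structure is $C \mapsto \lim_{P_p} \Phi(C_{ab})$. The Grothendieck--Witt space is
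\[\GW(\cC,\Phi) = \Omega\, \big|\mr{Pn}\, Q_\bullet(\cC,\Phi^{[1]})\big|.\]
It receives a natural map from $\mr{Pn}(\cC,\Phi)$, which is the space of endomorphisms of $0$.

The hyperbolic construction gives a homomorphism $\mr{hyp} \colon K_0(\cC) \to \pi_0 \GW(\cC,\Phi)$, and a Poincar\'e object with a Lagrangian $A$ has the same class as $\mr{hyp}(A)$ \cite{nine2}. Suppose that $A \to C$ is isotropic and put $C' = A^\perp/A$. Then $A^\perp$ is a Lagrangian of $C \oplus (-C')$ and $C'$ is a Lagrangian of $C' \oplus (-C')$, so
\begin{equation}\label{eqn.surgery}
[C] = [A^\perp/A] + [\mr{hyp}(A)].
\end{equation}

For a space $B$, the category $\cC^B = \mr{Fun}(B,\cC)$ has the Poincar\'e structure $\Phi^B(C) = \lim_{b \in B} \Phi(C_b)$, and $\mr{Pn}(\cC^B,\Phi^B) \simeq \mr{Map}(B,\mr{Pn}(\cC,\Phi))$. Evaluation at points of $B$ extends this to an infinite loop map $\GW(\cC^B,\Phi^B) \to \mr{Map}(B,\GW(\cC,\Phi))$.

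The following is the case of the real numbers of \cite[Theorem A]{hebestreitsteimle}.

\begin{theorem}[Hebestreit--Steimle]\label{thm.groupcompletion}
Placing a vector space in degree zero induces an equivalence from the group completion of the groupoid of non-degenerate real symmetric bilinear forms, under orthogonal sum, to $\GW(\cD,\Phi)$.
\end{theorem}

\subsection{Some homotopy groups}\label{sec.groups}

We have $\pi_{12}(S^5) \cong \bZ/30$, and this group injects into $\pi_7^s \cong \bZ/240$ under stabilisation \cite{toda}. The latter is generated by the Hopf map, so the $J$-homomorphism $\pi_8(B\Or) \to \pi_7^s$ is surjective. Finally, $\pi_6(\Or(5)) \cong \pi_6(\mr{Sp}(2)) = 0$ and $\pi_7(\Or/\Or(5)) \cong \bZ/8$ \cite{paechter}, so the image of $\pi_8(B\Or(5)) \to \pi_8(B\Or) \cong \bZ$ is $8\bZ$.

\begin{thebibliography}{GMTW09}

\bibitem[Ati69]{atiyah}
M.~F. Atiyah, \emph{The signature of fibre-bundles}, Global Analysis (Papers in Honor of K.~Kodaira), Univ. Tokyo Press, 1969, pp.~73--84.

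\bibitem[AD72]{atiyahdupont}
M.~F. Atiyah and J.~L. Dupont, \emph{Vector fields with finite singularities}, Acta Math. \textbf{128} (1972), 1--40.

\bibitem[BW87]{bokstedtwaldhausen}
M.~B\"okstedt and F.~Waldhausen, \emph{The map $BSG \to A(\ast) \to QS^0$}, Algebraic topology and algebraic $K$-theory, Ann. of Math. Stud., vol. 113, Princeton Univ. Press, 1987, pp.~418--431.

\bibitem[Bro66]{browder}
W.~Browder, \emph{Open and closed disc bundles}, Ann. of Math. (2) \textbf{83} (1966), 218--230.

\bibitem[BL74]{burghelealashof}
D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of diffeomorphisms. I, II}, Trans. Amer. Math. Soc. \textbf{196} (1974), 1--50.

\bibitem[CDH$^+$a]{nine1}
B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus, and W.~Steimle, \emph{Hermitian $K$-theory for stable $\infty$-categories I: Foundations}, Selecta Math. (N.S.) \textbf{29} (2023).

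\bibitem[CDH$^+$b]{nine2}
\bysame, \emph{Hermitian $K$-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

\bibitem[Ebe11]{ebert}
J.~Ebert, \emph{Algebraic independence of generalized MMM-classes}, Algebr. Geom. Topol. \textbf{11} (2011), 69--105.

\bibitem[FH78]{farrellhsiang}
F.~T. Farrell and W.~C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math., vol. XXXII, Part 1, Amer. Math. Soc., 1978, pp.~325--337.

\bibitem[FQ90]{freedmanquinn}
M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Mathematical Series, vol.~39, Princeton Univ. Press, 1990.

\bibitem[GMTW09]{gmtw}
S.~Galatius, I.~Madsen, U.~Tillmann, and M.~Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. \textbf{202} (2009), 195--239.

\bibitem[GLK22]{glk}
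M.~Gomez~Lopez and A.~Kupers, \emph{The homotopy type of the topological cobordism category}, Doc. Math. \textbf{27} (2022).

\bibitem[Hat83]{hatcher}
A.~E. Hatcher, \emph{A proof of the Smale conjecture, $\mr{Diff}(S^3) \simeq \Or(4)$}, Ann. of Math. (2) \textbf{117} (1983), 553--607.

\bibitem[HS21]{hebestreitsteimle}
F.~Hebestreit and W.~Steimle, \emph{Stable moduli spaces of hermitian forms}, with an appendix by Y.~Harpaz, arXiv:2103.13911.

\bibitem[Hir68]{hirsch}
M.~W. Hirsch, \emph{On tubular neighborhoods of piecewise linear and topological manifolds}, Conference on the Topology of Manifolds (Michigan State Univ., 1967), Prindle, Weber \& Schmidt, 1968, pp.~63--80.

\bibitem[Igu88]{igusa}
K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory \textbf{2} (1988), 1--355.

\bibitem[KS77]{kirbysiebenmann}
R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud., vol.~88, Princeton Univ. Press, 1977.

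\bibitem[Kis64]{kister}
J.~M. Kister, \emph{Microbundles are fibre bundles}, Ann. of Math. (2) \textbf{80} (1964), 190--199.

\bibitem[KL66]{kuiperlashof}
N.~H. Kuiper and R.~K. Lashof, \emph{Microbundles and bundles. I. Elementary theory}, Invent. Math. \textbf{1} (1966), 1--17.

\bibitem[KRW25]{kupersrw}
A.~Kupers and O.~Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, J. Amer. Math. Soc. \textbf{38} (2025), 63--178.

\bibitem[LM89]{lawsonmichelsohn}
H.~B. Lawson and M.-L. Michelsohn, \emph{Spin geometry}, Princeton Mathematical Series, vol.~38, Princeton Univ. Press, 1989.

\bibitem[May65]{mayer}
K.~H. Mayer, \emph{Elliptische Differentialoperatoren und Ganzzahligkeitss\"atze f\"ur charakteristische Zahlen}, Topology \textbf{4} (1965), 295--313.

\bibitem[Mil64]{milnor}
J.~Milnor, \emph{Microbundles. I}, Topology \textbf{3} (1964), suppl. 1, 53--80.

\bibitem[Pae56]{paechter}
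G.~F. Paechter, \emph{The groups $\pi_r(V_{n,m})$ (I)}, Quart. J. Math. Oxford (2) \textbf{7} (1956), 249--268.

\bibitem[RW24]{rwsignature}
O.~Randal-Williams, \emph{The family signature theorem}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{154} (2024).

\bibitem[Ste73]{stern73}
R.~J. Stern, \emph{Stability implies normal and disc bundles}, Bull. Amer. Math. Soc. \textbf{79} (1973), 133--135.

\bibitem[Ste75]{stern75}
\bysame, \emph{On topological and piecewise linear vector fields}, Topology \textbf{14} (1975), 257--269.

\bibitem[Tod62]{toda}
H.~Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Stud., vol.~49, Princeton Univ. Press, 1962.

\bibitem[WJR13]{wjr}
F.~Waldhausen, B.~Jahren, and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Stud., vol. 186, Princeton Univ. Press, 2013.

\bibitem[Wan23]{wang}
W.~Wang, \emph{A short note on $\pi_1\mr{Diff}_\partial(D^{4k})$ for $k \geq 3$}, arXiv:2307.03417.

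\bibitem[Wei93]{weiss}
M.~Weiss, \emph{Sph\`eres exotiques et l'espace de Whitehead}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{317} (1993), 885--888.

\bibitem[WW14]{weisswilliams}
M.~Weiss and B.~Williams, \emph{Automorphisms of manifolds and algebraic $K$-theory: Part III}, Mem. Amer. Math. Soc. \textbf{231} (2014), no.~1084.

\end{thebibliography}

\end{document}
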